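\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IU}{\mathrm{i}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Cl}{\mathsf{C}}

\begin{document}

\title[Gate counts in complexity geometry]{Sharp gate counts and diameter derived for Nielsen's complexity geometry by splitting the control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matching upper and lower bounds are proved for the number of two-qubit gates needed to approximate, with error $\epsilon$, an $n$-qubit unitary at distance at most $\Lambda$ from the identity in Nielsen's complexity geometry. For large penalty factors, and up to powers of $n$, the worst case is
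$\Lambda\exp\big((1+o(1))\sqrt{T\ln(n/\sqrt T)}\big)$ with $T=\ln(\Lambda/\epsilon^2)$, until this number reaches $4^n$. The gate count is therefore almost linear in the distance, but the ratio of the two is not bounded by any polynomial in $n$. The diameter of the geometry is shown to be $4^n\,2^{-\sqrt{n\log_2 n}+\cO(\sqrt n)}$. The circuits are constructed by splitting a control into a deterministic part and a small remainder, which is approximated by stratified Monte Carlo quadrature in time and frequency.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Optimal control formulation}
We study how many gates a quantum circuit needs in order to reproduce the solution of a continuous time control problem on the group $SU(2^n)$.

Let $\cP$ be the set of the $4^n-1$ Pauli strings, that is, the $n$-fold tensor products of $I,\sigma^x,\sigma^y,\sigma^z$ other than the identity. The \emph{weight} of a string is the number of its factors that differ from $I$. The strings play the role of Fourier modes: each $2^n\times 2^n$ matrix has a unique expansion $X=\sum_{P\in\cP\cup\{I\}}\hat X(P)P$. We write $\|X\|$ for the operator norm and
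\[
|X|_1:=\sum_P|\hat X(P)|\,,\qquad
|X|_2^2:=\sum_P|\hat X(P)|^2=2^{-n}\operatorname{tr}(X^*X)\,.
\]
Then $|X|_2\le\|X\|\le|X|_1\le 2^n|X|_2$ and $|XY|_1\le|X|_1|Y|_1$.

A \emph{control} is an integrable function $H$, on a bounded interval $[0,t_f]$, whose values are traceless Hermitian matrices. Let $H^{\rm loc}$ be the part of $H$ formed by the strings of weight at most two. For a penalty factor $p\in[1,\infty]$, the distance from the identity to $U\in SU(2^n)$ is
\begin{equation}\label{control}
\begin{split}
&d_p(U):=\inf_H\int_0^{t_f}\big(|H_t^{\rm loc}|_2^2+p^2|H_t-H_t^{\rm loc}|_2^2\big)^{1/2}\rd t\,,\\
&\mbox{subject to }\ \frac{\mathrm{d}U_t}{\mathrm{d}t}=\IU H_tU_t\,,\quad U_0=I\,,\quad U_{t_f}=U\,.
\end{split}
\end{equation}
When the constraint holds we say that $H$ \emph{generates} $U$. The choice $p=4^n$ is the metric of Nielsen, Dowling, Gu and Doherty \cite{NDGD}, and $p=\infty$ means that only two-local controls are admitted. The distance is nondecreasing in $p$, and it satisfies $d_p(UV)\le d_p(U)+d_p(V)$ and $d_p(U^{-1})=d_p(U)$. We denote the diameter by $D_p:=\sup_U d_p(U)$.

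The discrete counterpart of \eqref{control} is the gate count
\[
G_\epsilon(U):=\min\{G\ :\ \|U-V_G\cdots V_1\|\le\epsilon\}\,,
\]
where each $V_j$ is an arbitrary unitary acting on some pair of the $n$ qubits. Up to a phase every gate has bounded distance from the identity, so a short circuit gives a short path. The use of \eqref{control} as a model of circuit complexity, see \cite{Nielsen,BS}, rests on the converse, and this raises two questions.
\begin{enumerate}
\item How large can $G_\epsilon(U)$ be when $d_p(U)\le\Lambda$? In particular, is it at most $\Lambda$ times a polynomial in $n$?
\item A generic unitary needs about $4^n$ gates. Is the diameter of the geometry also $4^n$, up to a polynomial in $n$?
\end{enumerate}
Theorem~\ref{main} answers both. The exponents $1$ and $\ln 4$ suggested by the questions are correct, but in each case there is a superpolynomial correction factor, and we determine its logarithm asymptotically.

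\subsection{Relation to earlier work}
Our starting point is the analysis of residual neural networks by Kammonen, Kiessling, Plech\'a\v{c}, Sandberg, Szepessy and Tempone \cite{KKPSST}. They regard a deep network as a Monte Carlo discretization of a control problem, with times stratified over the layers and frequencies sampled in proportion to their amplitudes. They then divide the control into two parts and choose the division so that the variance of the quadrature becomes small. We apply this plan to circuits, with Pauli strings as the frequencies. The division that works here is different from theirs, and no estimate from \cite{KKPSST} is used.

The geometric approach to circuit size is due to Nielsen \cite{Nielsen}. The conversion of paths into circuits in \cite{NDGD} takes $\cO(n^6\Lambda^3)$ gates at constant accuracy. Brown extended this polynomial equivalence to a large family of metrics \cite{Brown2}, and he obtained exponential lower bounds on the diameter from the Bishop--Gromov inequality \cite{Brown1}. Two-local controls with arbitrary time dependence are also treated in \cite{PQSV}, and the randomized product formulas of \cite{Campbell,BCSWW,CHKT} give the quadratic bound $n^{\cO(1)}\Lambda^2/\epsilon^2$. The best lower bounds on $D_\infty$ that we are aware of are of order $2^n$, up to powers of $n$, while circuit synthesis \cite{SBM} gives an upper bound of order $4^n$.

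Simulation algorithms with almost linear cost, such as the rescaled Dyson series in \cite{BCSWW}, do not settle question (1). They access the control through an oracle, and the gates needed to implement that oracle for an arbitrary control are not counted. A Magnus expansion \cite{Magnus} of fixed high order is a natural way to reach the power $\Lambda^{1+\delta}$ when $p=\infty$. Our main contribution is thus the exact size of the overhead, including the proof that it is unavoidable, together with the value of the diameter.

Several tools have close predecessors. Lemma~\ref{MC} is a stratified form of the sampling in \cite{Campbell,BCSWW}, analyzed by the martingale method of \cite{CHKT}. Deterministic and random product formulas are combined in \cite{HW}. Lemma~\ref{split} resembles Hall's collection process \cite{Hall} and the iterated changes of frame in \cite{ADHH}; its particular feature is that each commutator order has its own time grid. Group commutators are the basis of the Solovay--Kitaev construction \cite{DN}, and identities of the kind used in Lemma~\ref{exact} appear in \cite{CBC}.

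\smallskip

Section~\ref{sec_main} states the result. Section~\ref{sec_mc} treats the Monte Carlo quadrature, and Section~\ref{sec_control} contains the constructions for the control problem. These are combined in Section~\ref{sec_proof} to prove the theorem, and Section~\ref{sec_concl} closes with what remains open.

\section{Statement and discussion of the main theorem}\label{sec_main}
For a radius $\Lambda$ and an accuracy $\epsilon$ we define
\begin{equation}\label{Tq}
T:=\ln\frac{\Lambda}{\epsilon^2}\,,\qquad q:=\frac{n}{\sqrt T}\,,\qquad \Psi:=\sqrt{T\ln q}\,.
\end{equation}
Our upper bound uses no ancillas, whereas the lower bound permits any number of them. A circuit $V$ with ancillas is said to approximate $U$ if $\|(I\otimes\langle0|)V(I\otimes|0\rangle)-U\|\le\epsilon$.

\begin{theorem}\label{main}
There are absolute constants $C$ and $n_0$ with the following property. Assume that $n\ge n_0$, $p\in[1,\infty]$, $1\le\Lambda\le4^n$, $0<\epsilon\le1/400$ and $T\le n^{3/2}$. Then every $U$ with $d_p(U)\le\Lambda$ satisfies
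\begin{equation}\label{upper}
G_\epsilon(U)\le Cn^5\Lambda\,e^{\Psi+3\sqrt T}+Cn^2\,\frac{4^n\Lambda^2}{p^2\epsilon^2}\,,
\end{equation}
and some $U$ with $d_p(U)\le\Lambda$ satisfies, even if ancillas are allowed,
\begin{equation}\label{lower}
G_\epsilon(U)\ge n^{-C}\min\big\{4^n,\ \Lambda\,e^{\Psi-6\sqrt T}\big\}\,.
\end{equation}
Moreover, with $D_*:=4^n\,2^{-\sqrt{n\log_2n}}$, the diameter obeys
\begin{equation}\label{diam}
n^{-C}\min\big\{p,\ D_*2^{-C\sqrt n}\big\}\le D_p\le\min\big\{2\pi p,\ D_*2^{C\sqrt n}\big\}\,.
\end{equation}
\end{theorem}

\begin{remark}
The assumption on $T$ gives $q\ge n^{1/4}$, and hence $\sqrt T\le2\Psi/\sqrt{\ln n}$. Every unitary has an exact circuit with $\cO(4^n)$ gates \cite{SBM}. The last term of \eqref{upper} vanishes if $p=\infty$, and it is at most $n^{\cO(1)}\Lambda$ if $p\ge4^n$ and $\epsilon\ge n^{-\cO(1)}$. In both cases the bounds match:
\[
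\max_{d_p(U)\le\Lambda}G_\epsilon(U)=n^{\cO(1)}\min\big\{4^n,\ \Lambda\,e^{(1+o(1))\Psi}\big\}\,,
\]
where the power of $n$ may have either sign. For example, let $p=\infty$, $\Lambda=1$ and $\epsilon=2^{-n}$. Then a two-local evolution of unit length may require $2^{\sqrt{n\log_2n}+\cO(\sqrt n)}$ gates. So no gate count that is polynomial in $n$ and $\ln(1/\epsilon)$ can hold for arbitrary time dependence.
\end{remark}

\begin{corollary}
Let $n\ge n_0$, $p\ge4^n$ and $\epsilon=1/400$. For each $\delta\in(0,1]$ all unitaries satisfy
\[
G_\epsilon(U)\le n^{\cO(1/\delta)}\big(1+d_p(U)\big)^{1+\delta}\,,
\]
but some unitary satisfies $G_\epsilon(U)\ge2^{\sqrt{n\log_2n}-\cO(\sqrt n)}\big(1+d_p(U)\big)$.
\end{corollary}
\begin{proof}
By \eqref{diam}, after enlarging $n_0$, all distances are at most $4^n$. The first claim then follows from \eqref{upper} and $\Psi+3\sqrt T\le4\sqrt{T\ln n}\le\delta T+4\delta^{-1}\ln n$. For the second claim use \eqref{lower} with $\Lambda=4^n$, and bound the distance by \eqref{diam}.
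\end{proof}

The form of $\Psi$ can be explained informally. Commutators of order $j$ involve roughly $q^j$ strings. If these are turned into gates on a time grid of spacing $q^{j-k}$, then each of the orders $j=1,\ldots,k$ costs about $\Lambda q^k$ gates. The product of the spacings leaves a remainder of total amplitude about $\Lambda q^{-k^2/2}$, and Monte Carlo quadrature of this remainder takes about $\Lambda^2q^{-k^2}/\epsilon^2$ samples. To leading order the two costs balance when $q^{k^2}=\Lambda/\epsilon^2$, which means $q^k=e^\Psi$. The lower bound uses the same scales in reverse: a path of unit length can set about $q^k$ amplitudes of size $q^{-k^2/2}$ independently.

The sampling is needed for the sharp constant. At fixed $\epsilon$, simply discarding the remainder would replace $\Psi$ by about $\sqrt2\,\Psi$.

\section{Monte Carlo approximation in time and frequency}\label{sec_mc}
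A \emph{rotation} is a unitary $e^{\IU\theta P}$ with $P\in\cP$ and $\theta\in\mathbb R$. It is a product of at most $2n$ gates, because conjugation by a suitable two-qubit Clifford gate lowers the weight of $P$ by one. A \emph{pulse control with $r$ pulses} is a control that equals a constant multiple of a single string on each of $r$ disjoint intervals and vanishes elsewhere. It generates a product of $r$ rotations.

We use the matrix Azuma inequality \cite[Theorem 7.1]{Tropp}, applied to Hermitian dilations. It states that if $\xi_1,\ldots,\xi_L$ are martingale differences with values in the $2^n\times2^n$ matrices and $\|\xi_\ell\|\le c$, then
\begin{equation}\label{azuma}
\mathbb P\Big(\big\|\sum_{\ell}\xi_\ell\big\|\ge x\Big)\le2^{n+1}e^{-x^2/(8Lc^2)}\,.
\end{equation}

\begin{lemma}[Stratified quadrature]\label{MC}
Suppose that $B+E$ generates $U$, where $B$ is a pulse control with $r$ pulses, and let $\lambda:=\int|E_t|_1\rd t$. Then for $0<\epsilon\le1$
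\[
G_\epsilon(U)\le2n\big(r+2\lceil100\,n\lambda^2/\epsilon^2\rceil\big)\,.
\]
\end{lemma}
\begin{proof}
We may assume $\lambda>0$. Let $L:=\lceil100\,n\lambda^2/\epsilon^2\rceil$ and $h:=\lambda/L$. Divide the time axis into consecutive intervals $I_1,\ldots,I_L$ with $\int_{I_\ell}|E_t|_1\rd t=h$. Let $W_t$ be the path driven by $B$ alone. Then $U=W_{t_f}Z_L\cdots Z_1$, where $Z_\ell$ is generated by the control $W_t^{-1}E_tW_t$ on $I_\ell$.

Independently for each $\ell$, draw $(t_\ell,P_\ell)\in I_\ell\times\cP$ with density $|\hat E_t(P)|/h$. Let $\varsigma_\ell$ be the sign of $\hat E_{t_\ell}(P_\ell)$, and set
\[
Y_\ell:=W_{t_\ell}^{-1}e^{\IU h\varsigma_\ell P_\ell}W_{t_\ell}\,,\qquad V:=W_{t_f}Y_L\cdots Y_1\,.
\]
Thus $V$ arises from the pulses of $B$ by inserting one rotation at each time $t_\ell$. An insertion cuts at most one pulse in two, so $V$ is a product of at most $r+2L$ rotations.

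Both $Z_\ell$ and $\E Y_\ell$ are within $h^2/2$, in operator norm, of $I+\IU\int_{I_\ell}W_t^{-1}E_tW_t\rd t$. Hence $\|\E Y_\ell-Z_\ell\|\le h^2$. In the telescoping sum
\[
U^{-1}V-I=\sum_{\ell=1}^L(Z_\ell\cdots Z_1)^{-1}(Y_\ell-Z_\ell)\,Y_{\ell-1}\cdots Y_1
\]
we can therefore replace each $Y_\ell-Z_\ell$ by $Y_\ell-\E Y_\ell$ at a total cost of $Lh^2$. The new terms are martingale differences of norm at most $2h$. For $x=8\lambda\sqrt{n/L}$ the right hand side of \eqref{azuma} is $2^{n+1}e^{-2n}<1$. Some outcome thus satisfies $\|U-V\|\le8\lambda\sqrt{n/L}+\lambda^2/L\le\epsilon$.
\end{proof}

\section{Constructions for the control problem}\label{sec_control}

\subsection{A splitting with small variance}
The next lemma changes the control, but not its end point, so that Lemma~\ref{MC} applies with a very small $\lambda$.

\begin{lemma}[Splitting of the control]\label{split}
Suppose that $H$ generates $U$, that $\int|H^{\rm loc}|_1\le a$ with $a\ge1$, and that $\int|H-H^{\rm loc}|_1\le a'$. Let $q\ge1$ be real and $k\ge1$ an integer. Then $U$ is also generated by a control $B+\bar E$, where $B$ is a pulse control with at most
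\[
37\,k^2a\,q^{k+1}e^{3n/q}
\]
pulses, and
\[
\int|\bar E|_1\le3\big(a\,q^{-k(k-1)/2}+a'\big)\,.
\]
\end{lemma}
\begin{proof}
\emph{Weighted norms.} Give a string of weight $w$ the degree $\max(w-1,1)$. Two strings $Q,P$ can fail to commute only if their supports meet. In that case $[Q,P]=\pm2\IU P'$ for a string $P'$ with $\deg P'\le\deg Q+\deg P$. The number $N_j$ of strings of degree at most $j$ satisfies
\begin{equation}\label{Nj}
N_j+1=\sum_{w\le j+1}\binom nw3^w\le q^{j+1}(1+3/q)^n\le q^{j+1}e^{3n/q}\,.
\end{equation}
Let $\tau_j:=\min(q^{j-k},1)$, $\beta_j:=\tau_1\cdots\tau_j$ and $\beta_0:=1$. The sequence $\beta_j$ is nonincreasing and equals $q^{-k(k-1)/2}$ for $j\ge k$. Since $\tau_j$ is nondecreasing, we also have $\beta_{i+j}\ge\beta_i\beta_j$. For traceless $X$ and $j\ge1$ define
\[
|X|_{(j)}:=\sum_{P\in\cP}\frac{|\hat X(P)|}{\beta_{\max(\deg P,\,j)-1}}\,,
\]
which is nondecreasing in $j$. If $\deg Q\le j$, the string $P'$ above has $\max(\deg P',j+1)\le j+\deg P$, and $\beta_{j+\deg P-1}\ge\beta_j\beta_{\deg P-1}$. For every combination $S$ of strings of degree at most $j$ it follows that
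\begin{equation}\label{comm}
|[S,X]|_{(j+1)}\le\frac{2|S|_1}{\beta_j}\,|X|_{(1)}\,.
\end{equation}

\smallskip
\noindent\emph{The induction.} We show for $j=1,\ldots,k+1$ that $U$ is generated by some $B+E+F$, where $B$ is a pulse control and
\begin{equation}\label{inv}
\mu:=\int\big(|B|_{(1)}+|E|_{(j)}\big)\le(1+\tfrac1k)^{j-1}a\,,\qquad
\int|F|_1\le(1+\tfrac1k)^{j-1}a'\,.
\end{equation}
For $j=1$ take $B=0$, $E=H^{\rm loc}$ and $F=H-H^{\rm loc}$.

Assume \eqref{inv} for some $j\le k$, and let $A$ be the part of $E$ of degree at most $j$. Then $\int|A|_1=\beta_{j-1}\int|A|_{(j)}\le3a\beta_{j-1}$. Divide the time axis into
\[
L_j:=\lceil36\,ka/\tau_j\rceil
\]
consecutive strata with equal integrals of $|A|_1$. After each stratum insert a new time interval on which $B,E,F$ and $A$ vanish. This does not affect $U$. On the new interval let $A'$ consist of at most $N_j$ pulses, one for each string, chosen so that the integral of $A'$ equals the integral of $A$ over the preceding stratum. Elsewhere let $A'=0$. Then
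\begin{equation}\label{Aprime}
\int|A'|_{(1)}\le\int|A'|_{(j)}\le\int|A|_{(j)}\le\mu\,.
\end{equation}

The function $S_t:=\int_0^t(A-A')$ vanishes at the start of each stratum and at the final time. During an inserted interval each of its coefficients moves monotonically to zero. Therefore
\[
|S_t|_1\le\frac{3a\beta_{j-1}}{L_j}\le\frac{\beta_j}{12k}\,.
\]
For $0\le u\le1$ write $\cA_uX:=e^{-\IU uS}Xe^{\IU uS}$. We expand $\cA_u$ in iterated commutators and use \eqref{comm} together with $|\cdot|_{(1)}\le|\cdot|_{(j+1)}$. Since $e^{1/(6k)}-1\le1/(3k)$, this gives
\begin{equation}\label{Ad}
|(\cA_u-1)X|_{(j+1)}\le\frac1{3k}|X|_{(1)}\,.
\end{equation}
Submultiplicativity also gives $|\cA_1X|_1\le e^{2|S|_1}|X|_1\le(1+\frac1k)|X|_1$.

Let $U_t$ be the path driven by $B+E+F$. The path $e^{-\IU S_t}U_t$ also leads from $I$ to $U$, and by Duhamel's formula its control is
\[
\cA_1(B+E+F)-\int_0^1\cA_u(A-A')\rd u=(B+A')+\tilde E+\cA_1F\,,
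\]
where
\[
\tilde E:=(E-A)+(\cA_1-1)(B+E)-\int_0^1(\cA_u-1)(A-A')\rd u\,.
\]
All strings in $E-A$ have degree at least $j+1$, so $|E-A|_{(j+1)}=|E|_{(j)}-|A|_{(j)}$. From \eqref{Aprime} and \eqref{Ad} we obtain
\[
\int\big(|B+A'|_{(1)}+|\tilde E|_{(j+1)}\big)\le\mu+\frac{\mu+2\mu}{3k}=(1+\tfrac1k)\mu\,.
\]
Hence $(B+A',\tilde E,\cA_1F)$ satisfies \eqref{inv} with $j+1$ in place of $j$.

\smallskip
\noindent\emph{Counting.} The control $B+A'$ is again a pulse control. Each inserted interval carries at most $N_j$ new pulses and cuts at most one old pulse. By \eqref{Nj}, step $j$ thus adds at most $L_j(N_j+1)\le37\,ka\,q^{k+1}e^{3n/q}$ pulses. After $k$ steps we put $\bar E:=E+F$ and use $|E|_1=\beta_k|E|_{(k+1)}$ in \eqref{inv}.
\end{proof}

\subsection{Many small amplitudes at unit cost}
We now construct short paths with many free parameters.

\begin{lemma}[A layer with $K$ amplitudes]\label{layer}
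Let $b\ge1$ and $k\ge2$ be integers with $kb<n$, and let
\[
K:=b^k\,,\qquad\theta_*:=(100b)^{-k(k+1)/2}\,.
\]
There is a set of $K$ strings with the following property. For every real combination $\Theta$ of these strings, with coefficients of modulus at most $\theta_*$, there is a traceless Hermitian $X$ such that $W=e^{\IU X}$ satisfies $d_\infty(W)\le1$ and
\begin{equation}\label{layer_err}
|X-\Theta|_1\le\frac{|\Theta|_2}{100}\,,\qquad|W-I-\IU\Theta|_1\le\frac{|\Theta|_2}{100}\,.
\end{equation}
\end{lemma}
\begin{proof}
Label one qubit by $0$ and $kb$ others by $(j,m)$, where $1\le j\le k$ and $m\in[b]:=\{1,\ldots,b\}$. Let $P_{j,m}:=\sigma^y_0\sigma^z_{j,m}$, and define
\[
Q_{(m)}:=\sigma^x_0\sigma^z_{1,m}\,,\qquad
Q_{(\alpha,m)}:=\tfrac{\IU}{2}[P_{j,m},Q_\alpha]\quad\mbox{for }\alpha\in[b]^{j-1},\ j\ge2\,.
\]
By induction, $Q_{(m_1,\ldots,m_j)}$ equals $\sigma^z_{1,m_1}\cdots\sigma^z_{j,m_j}$ times $\pm\sigma_0^x$ or $\pm\sigma_0^z$. Up to signs, the $Q_\alpha$ with $\alpha\in[b]^k$ are therefore $K$ distinct strings, and they form the required set.

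Put $s_j:=(100b)^{j-k-1}$ and $u_j:=b^js_1\cdots s_j$. Then $u_1\le10^{-4}$, and $u_j\le u_{j-1}/100$ for $2\le j\le k$. Let $\eta_j:=u_1+9(u_1+\cdots+u_{j-1})$, so that $\eta_j\le11u_1$. We prove the following claim for $j=1,\ldots,k$. If $\Theta=\sum_{\alpha\in[b]^j}\theta_\alpha Q_\alpha$ with real $|\theta_\alpha|\le s_1\cdots s_j$, which implies $|\Theta|_1\le u_j$, then there is a $W$ with
\begin{equation}\label{claim}
d_\infty(W)\le s_{j+1}\,,\qquad|W-I-\IU\Theta|_1\le\eta_j|\Theta|_1\,.
\end{equation}
For $j=1$ the matrix $\Theta$ is two-local. We take $W=e^{\IU\Theta}$ and use $e^x-1-x\le x^2$ for $0\le x\le1$.

For $j\ge2$ let $\Theta_m:=s_j^{-1}\sum_{\alpha\in[b]^{j-1}}\theta_{(\alpha,m)}Q_\alpha$ and $w_m:=s_j|\Theta_m|_1$. Then
\[
\Theta=\sum_m\tfrac{\IU s_j}2[P_{j,m},\Theta_m]\,,\qquad\sum_mw_m=|\Theta|_1\,.
\]
Let $h_m$ be the unitary that the claim at level $j-1$ assigns to $\Theta_m$. It satisfies $|h_m^{\pm1}-I|_1\le2|\Theta_m|_1\le2u_{j-1}$. Define $\varphi:=\frac12\arcsin(s_j/2)\le s_j/2$ and
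\[
g_m:=e^{\IU\varphi P_{j,m}}\,,\qquad\Gamma_m:=g_mh_mg_m^{-2}h_m^{-1}g_m\,,\qquad W:=\Gamma_1\cdots\Gamma_b\,.
\]
Then $d_\infty(W)\le b(2s_j+4\varphi)\le4bs_j\le s_{j+1}$.

To estimate the error, we insert $g_m=\cos\varphi\,I+\IU\sin\varphi\,P_{j,m}$ and find the exact identities
\[
\Delta_m:=g_mh_mg_m^{-1}-g_m^{-1}h_mg_m=\tfrac{\IU s_j}2[P_{j,m},h_m-I]\,,\qquad
\Gamma_m-I=\Delta_m\,g_m^{-1}h_m^{-1}g_m\,.
\]
The first shows that $|\Delta_m|_1\le2w_m$ and $|\sum_m\Delta_m-\IU\Theta|_1\le\eta_{j-1}|\Theta|_1$. The second, with $|g_m^{\pm1}|_1\le\sqrt2$, shows that $|\Gamma_m-I-\Delta_m|_1\le8u_{j-1}w_m$. In particular $|\Gamma_m-I|_1\le3w_m$, and expanding the product gives
\[
\Big|W-I-\sum_m(\Gamma_m-I)\Big|_1\le(3|\Theta|_1)^2\le u_{j-1}|\Theta|_1\,.
\]
These three errors add up to at most $(\eta_{j-1}+9u_{j-1})|\Theta|_1$, which proves \eqref{claim}.

For $j=k$ we have $s_{k+1}=1$ and $s_1\cdots s_k=\theta_*$. Define $\IU X:=\log W$ by the power series at $I$. In the computational basis of the qubits other than $0$, the matrix $W$ is block diagonal with blocks in $SU(2)$ close to the identity. Hence $X$ is Hermitian and traceless. Also $|\IU X-(W-I)|_1\le|W-I|_1^2\le u_1|\Theta|_1$. Since $k\ge2$, both errors in \eqref{layer_err} are at most
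\[
12u_1|\Theta|_1\le12\,b^{1+k/2}(100b)^{-k}|\Theta|_2\le|\Theta|_2/100\,.\qedhere
\]
\end{proof}

The last construction will remove a very small error exactly.

\begin{lemma}[Exact small rotations]\label{exact}
For $P\in\cP$ and $|\theta|\le1$ we have $d_\infty(e^{\IU\theta P})\le8n^3|\theta|^{1/(2n)}$.
\end{lemma}
\begin{proof}
We show that $d_\infty(e^{\IU\theta P})\le6^m|\theta|^{2^{-m}}$ if the weight of $P$ is at most $2^m+1$. The lemma follows by taking $m=\lceil\log_2n\rceil$. The assertion is clear for weight at most two, and for $\theta=0$.

Otherwise, cut $P$ at a middle qubit of its support to obtain anticommuting strings $P',P''$ of weight at most $2^{m-1}+1$ with $P'P''=\IU P$. Let $\varphi_1:=\sqrt{|\theta|}/2$. Then
\[
\begin{split}
e^{-\IU\varphi_1P'}e^{\IU\theta P}e^{-\IU\varphi_1P'}&=\cos\theta\cos2\varphi_1\,I-\IU\cos\theta\sin2\varphi_1\,P'+\IU\sin\theta\,P\,,\\
e^{\IU\varphi_2P''}e^{-2\IU\varphi_3P'}e^{-\IU\varphi_2P''}&=\cos2\varphi_3\,I-\IU\sin2\varphi_3\,(\cos2\varphi_2\,P'+\sin2\varphi_2\,P)\,.
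\end{split}
\]
The two lines agree for $2\varphi_2=-\arctan(\tan\theta/\sin2\varphi_1)$ and $2\varphi_3=\arccos(\cos\theta\cos2\varphi_1)$. These angles satisfy $|\varphi_2|\le\sqrt{|\theta|}$ and $2\varphi_3\le|\theta|+2\varphi_1\le2\sqrt{|\theta|}$. So $e^{\IU\theta P}$ is a product of six rotations about $P'$ and $P''$ with angles of modulus at most $\sqrt{|\theta|}$, and induction on $m$ applies.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_proof}
\begin{proof}[Proof of Theorem \ref{main}]
Throughout, $n$ is large and all implied constants are absolute. The argument has five steps:
\begin{itemize}
\item[1.] balance the two parts of the control, which gives \eqref{upper};
\item[2.] fix the parameters in Lemma~\ref{layer} and move its strings by Clifford conjugation;
\item[3.] compose layers with random amplitudes, which gives \eqref{lower};
\item[4.] build an arbitrary unitary layer by layer, which bounds $D_p$ from above;
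\item[5.] combine \eqref{upper} and \eqref{lower} to bound $D_p$ from below.
\end{itemize}

\smallskip
\noindent{\it Step 1.} [Upper bound on the gate count]
Take a control of cost at most $2\Lambda$ that generates $U$. There are at most $9n^2$ strings of weight at most two, so Lemma~\ref{split} applies with $a=6n\Lambda$ and $a'=2^{n+1}\Lambda/p$. We use $q$ from \eqref{Tq} and $k=\lceil\sqrt{T/\ln q}\,\rceil+1$. Then
\[
q^{-k(k-1)/2}\le e^{-T/2}=\frac{\epsilon}{\sqrt\Lambda}\,,\qquad q^{k+1}\le q^3e^\Psi\,,\qquad kq\le3n\,,\qquad\frac{3n}q=3\sqrt T\,.
\]
The splitting therefore has
\[
r=\cO\big(n^4\Lambda e^{\Psi+3\sqrt T}\big)\ \mbox{ pulses}\quad\mbox{and}\quad
\lambda=\int|\bar E|_1=\cO\big(n\epsilon\sqrt\Lambda+2^n\Lambda/p\big)\,.
\]
Lemma~\ref{MC} now yields \eqref{upper}.

\smallskip
\noindent{\it Step 2.} [Choice of the layers]
Suppose that $36\ln q\le T\le n^{3/2}$, with $q$ and $\Psi$ defined from $T$ as in \eqref{Tq}. In Lemma~\ref{layer} choose
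\[
b=\lfloor q/100\rfloor\ge q/200\,,\qquad k=\lfloor\sqrt{T/\ln q}\rfloor-4\ge2\,.
\]
Then $k\le\sqrt T$ and $kb\le n/100$. We also have $k\ln q\ge\Psi-5\ln n$ and $k(k+2)+16\le T/\ln q$. Since $\ln200<6$ and $q\ge n^{1/4}$, it follows that
\begin{equation}\label{param}
K\ge n^{-5}e^{\Psi-6\sqrt T}\,,\qquad\frac{\theta_*^2}{K}\ge q^{-k(k+2)}\ge n^4e^{-T}\,.
\end{equation}

We recall two standard facts on the Clifford group, cf.\ \cite{AG}. Conjugation by its elements permutes $\cP$ up to signs, and this action is transitive. Each element $\Cl$ is, up to a phase, a product of $\cO(n^2)$ gates. The second fact provides a constant $c_0\ge1$ such that
\begin{equation}\label{cliff}
d_\infty(\Cl W\Cl^{-1})\le c_0n^2\quad\mbox{whenever }d_\infty(W)\le2\pi\,.
\end{equation}
We call the image of the $K$ strings of Lemma~\ref{layer} under a Clifford conjugation a \emph{frame}. Such a conjugation preserves $|\cdot|_1$ and $|\cdot|_2$. So Lemma~\ref{layer} holds for every frame, with cost $c_0n^2$ in place of $1$. By transitivity, the frame given by a uniformly random $\Cl$ contains any fixed string with probability
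\[
\gamma:=\frac K{4^n-1}\,.
\]

\smallskip
\noindent{\it Step 3.} [Lower bound on the gate count]
As $d_p\le d_\infty$, it is enough to consider $p=\infty$. Let $G$ be the largest gate count, with ancillas allowed, in the ball of radius $\Lambda$. A one-qubit rotation by the angle $1$ shows that $G\ge1$. If $T<36\ln q$, then $\Lambda e^\Psi\le n^{42}$ and \eqref{lower} follows. We may therefore use Step 2.

Let $L:=1+\lfloor(\Lambda-1)/(c_0n^2)\rfloor$, so that $L\ge\Lambda/(2c_0n^2)$. The union of $L$ independent random frames has expected size $(4^n-1)(1-(1-\gamma)^L)$. We can thus fix $L$ frames whose union has
\begin{equation}\label{J}
J\ge\tfrac12\min\{KL,\ 4^n-1\}
\end{equation}
elements. After a common conjugation, the first frame is the original one from Lemma~\ref{layer}. Assign each of the $J$ strings to one frame that contains it.

Let $\nu:=10\epsilon\le1/40$, and give the $J$ strings independent coefficients $\pm\nu/\sqrt J$ with uniformly random signs. Let $\Theta_\ell$ be the sum of the terms assigned to frame $\ell$, and let $\Theta:=\sum_\ell\Theta_\ell$. The numbers $\nu_\ell:=|\Theta_\ell|_2$ are deterministic, and
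\[
\sum_\ell\nu_\ell^2=\nu^2\,,\qquad\E\Theta_\ell=0\,,\qquad\E\Theta_\ell^2=\nu_\ell^2I\,.
\]
By \eqref{J} and $\Lambda\le4^n$ we have $\nu^2/J=\cO(n^2e^{-T})$, which is at most $\theta_*^2$ by \eqref{param}. Lemma~\ref{layer} therefore gives unitaries
\[
W_\ell=I+\IU\Theta_\ell+R_\ell\,,\qquad\|R_\ell\|\le\nu_\ell/100\,,
\]
where $W_\ell$ is a function of $\Theta_\ell$. If $W_\ell$ serves for $\Theta_\ell$, then $W_\ell^*$ serves for $-\Theta_\ell$, and we choose the function to have this symmetry. Put $V_0:=I$ and $V_\ell:=W_\ell\cdots W_1$. For every choice of signs, $d_\infty(V_L)\le1+(L-1)c_0n^2\le\Lambda$.

\smallskip
\noindent{\it The errors of the layers add in mean square.}
The symmetry gives $\E W_\ell-I=-\frac12\E[(W_\ell-I)^*(W_\ell-I)]$. Since $(W_\ell-I)^*(W_\ell-I)\preceq2\Theta_\ell^2+2R_\ell^*R_\ell$, we obtain $\|\E W_\ell-I\|\le2\nu_\ell^2$. By independence,
\[
\E|V_\ell-I|_2^2\le2\|\E V_\ell-I\|\le4\nu^2\,.
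\]
From $V_L-I=\sum_\ell(W_\ell-I)V_{\ell-1}$ we get the error representation
\[
V_L-I-\IU\Theta=\sum_\ell(R_\ell-\E R_\ell)V_{\ell-1}+\sum_\ell\IU\Theta_\ell(V_{\ell-1}-I)+\sum_\ell(\E W_\ell-I)V_{\ell-1}\,.
\]
The first two sums are martingales. Their mean squares in the norm $|\cdot|_2$ are at most $\nu^2/10^4$ and $\sum_\ell\nu_\ell^2\,\E|V_{\ell-1}-I|_2^2\le4\nu^4$, respectively. The third sum has norm at most $2\nu^2$. Hence
\[
\big(\E|V_L-I-\IU\Theta|_2^2\big)^{1/2}\le\nu/100+4\nu^2\le0.11\,\nu\,.
\]
By Markov's inequality, at least half of the $2^J$ sign patterns satisfy $|V_L-I-\IU\Theta|_2\le\nu/5$. We call these patterns good.

\smallskip
\noindent{\it Counting circuits.}
A circuit with $G$ gates touches at most $2G$ ancillas, so each gate has at most $(n+2G)^2$ possible positions. Round each gate to a fixed $(\epsilon/G)$-net of $U(4)$, which can be taken of size $(G/\epsilon)^{\cO(1)}$. This produces a set $\mathcal N$ of $2^n\times2^n$ matrices, with
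\[
\ln|\mathcal N|=\cO\big(G\ln(nG/\epsilon)\big)\,,
\]
such that every $V_L$ is within $2\epsilon=\nu/5$ of $\mathcal N$ in operator norm.

For a good pattern, $I+\IU\Theta$ is thus within $\nu/2$ of a point of $\mathcal N$ in the norm $|\cdot|_2$. Two good patterns that share such a point satisfy $|\Theta-\Theta'|_2\le\nu$, so they differ in at most $J/4$ signs. By Hoeffding's inequality a Hamming ball of radius $J/4$ has at most $2^Je^{-J/8}$ elements. Consequently $|\mathcal N|\ge e^{J/8}/2$.

If $G>4^n$ there is nothing to prove. Otherwise $\ln(nG/\epsilon)=\cO(n^{3/2})$, and so $J=\cO(n^{3/2}G)$. Together with \eqref{J} and \eqref{param} this proves \eqref{lower}.

\smallskip
\noindent{\it Step 4.} [Layer by layer synthesis]
The distance $d_1$ comes from the bi-invariant metric, whose geodesics through $I$ are one-parameter subgroups. Thus $d_1(U)$ is the least value of $|H|_2$ over traceless Hermitian $H$ with $e^{\IU H}=U$. There is always such an $H$ with eigenvalues in $[-2\pi,2\pi]$, so $D_1\le2\pi$ and $D_p\le2\pi p$. For traceless Hermitian $H$ and $X$, Duhamel's formula shows that the path $s\mapsto e^{\IU(X+s(H-X))}e^{-\IU X}$, $0\le s\le1$, has speed at most $|H-X|_2$. Therefore
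\begin{equation}\label{lip}
d_1(e^{\IU H}e^{-\IU X})\le|H-X|_2\,.
\end{equation}

We use Step 2 with $T=n\ln4$. Whenever $T=n\ln4+\cO(1)$ we have $\ln q=\frac12\ln n+\cO(1)$, and hence
\begin{equation}\label{Psi}
e^\Psi=2^{\sqrt{n\log_2n}+\cO(\sqrt n)}\,.
\end{equation}
In addition, \eqref{param} gives $\theta_*\ge2\pi\sqrt\gamma$. We claim that for every $U$ there is a $W$ with
\begin{equation}\label{contract}
d_\infty(W)\le c_0n^2\,,\qquad d_1(UW^{-1})^2\le(1-\gamma/2)\,d_1(U)^2\,.
\end{equation}

Write $U=e^{\IU H}$ with $|H|_2=\rho:=d_1(U)$. If some string has $|\hat H(P)|\ge\sqrt\gamma\,\rho$, take $W=e^{\IU\hat H(P)P}$. This is a Clifford conjugate of a one-qubit rotation, so \eqref{cliff} and \eqref{lip} give \eqref{contract}.

Otherwise all coefficients of $H$ have modulus below $\sqrt\gamma\,\rho\le\theta_*$. Let $\Theta$ be the part of $H$ supported on a frame. The mean of $|\Theta|_2^2$ over a random frame is $\gamma\rho^2$, so we can choose the frame with $|\Theta|_2\ge\sqrt\gamma\,\rho$. Lemma~\ref{layer} gives $W=e^{\IU(\Theta+R)}$, of cost at most $c_0n^2$, with $|R|_1\le|\Theta|_2/100$. Every coefficient of $H-\Theta$ has modulus at most $|\Theta|_2$, and therefore
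\[
|H-\Theta-R|_2^2\le\rho^2-|\Theta|_2^2+2|\Theta|_2|R|_1+|R|_1^2\le\rho^2-\tfrac12|\Theta|_2^2\,.
\]
By \eqref{lip}, this proves \eqref{contract} in the second case as well.

Now apply \eqref{contract} repeatedly, each time to the current residual. After $\cO(n^2/\gamma)$ layers, of total cost $\cO(n^44^n/K)$, the residual $U'$ satisfies $d_1(U')\le2^{-6n^2}$.

From then on we remove, at each step, only the largest Pauli coefficient of the minimal logarithm of the residual. By \eqref{lip}, such a step multiplies $d_1$ by at most $(1-4^{-n})^{1/2}$, and the angle removed is at most the current value of $d_1$. By Lemma~\ref{exact}, all these steps together cost at most
\[
8n^3\,2^{-3n}\sum_{m\ge0}e^{-m/(4n4^n)}\le8n^3\,2^{-3n}(1+4n4^n)=\cO(1)\,.
\]
We run them on consecutive time intervals of summable lengths. The result is an integrable two-local control, and it generates $U'$ because the residuals tend to $I$. We conclude that $D_p\le D_\infty=\cO(n^44^n/K)$. In view of \eqref{param} and \eqref{Psi}, this is the upper bound in \eqref{diam}.

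\smallskip
\noindent{\it Step 5.} [Lower bound on the diameter]
Fix $\epsilon=1/400$. By \eqref{lower} with $\Lambda=4^n$, some unitary needs at least $n^{-\cO(1)}4^n$ gates. We have $D_p\le4^n$ by Step 4. We also have $D_p\ge1$, since $d_p(U)\ge|U-I|_2$. So \eqref{upper} applies to this unitary with $\Lambda=D_p$.

For this choice $T\le n\ln4+\cO(1)$, and $\Psi$ is increasing in $T$ on that range. Using \eqref{Psi} we obtain
\[
n^{-\cO(1)}4^n\le D_p\,2^{\sqrt{n\log_2n}+\cO(\sqrt n)}+4^n\frac{D_p^2}{p^2}\,.
\]
One of the two terms on the right is at least half of the left hand side, which gives the lower bound in \eqref{diam}.
\end{proof}

\section{Conclusions}\label{sec_concl}
A control on $SU(2^n)$ can be split into pulses on a hierarchy of time grids and a remainder that is sampled in time and frequency. For large penalties this converts a path of length $\Lambda$ into a circuit with $n^{\cO(1)}\Lambda e^{(1+o(1))\Psi}$ gates. Paths built from nested commutators show that the overhead cannot be improved in the worst case, even with ancillas. The same paths make the diameter of the geometry smaller than the generic gate count by the factor $2^{\sqrt{n\log_2n}+\cO(\sqrt n)}$.

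The powers of $n$ in Theorem~\ref{main} are not sharp, so the exact gate count at distances polynomial in $n$ remains open. Our constructions also use interactions between all pairs of qubits, and they do not determine the overhead for nearest neighbour interactions on a lattice.

\end{document}
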